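# Null Controllability of the Incompressible Stokes Equations in Unbounded Domains Using Controls on Thick Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Stokes equations with no-slip walls in an arbitrary, possibly unbounded, domain of uniform class $C^2$. We prove that they are null controllable by a force supported in a measurable set if and only if that set is thick. The cost of control in time $T\le1$ is then at most $e^{C/T}$. The proof rests on a Carleman estimate for the vorticity which uses no boundary condition. We also obtain local exact controllability of the Navier-Stokes equations to flows such as Poiseuille flow in an infinite pipe.

## 1. Introduction

Let a viscous incompressible fluid fill a domain $\Omega\subset\mathbb R^d$, $d\ge2$, whose walls are uniformly of class $C^2$. Nothing is assumed about the size of $\Omega$ or its shape at infinity. Exterior domains, half-spaces, layers, infinite pipes, aperture domains and periodic porous media are all allowed. If the viscosity is normalized to one and a force $f$ acts in a measurable set $\omega\subset\Omega$, the velocity $U$ and the pressure $p$ satisfy
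$$
\begin{aligned}
&\partial_tU+(U\cdot\nabla)U-\Delta U+\nabla p=1_\omega f,\qquad \operatorname{div}U=0\quad\text{in }\Omega\times(0,T),\\
&U=0\quad\text{on }\partial\Omega\times(0,T),\qquad U(0)=U_0 .
\end{aligned}\tag{1.1}
$$
Linearization at the fluid at rest gives the Stokes system
$$
\begin{aligned}
&\partial_ty-\Delta y+\nabla p=1_\omega f,\qquad \operatorname{div}y=0\quad\text{in }\Omega\times(0,T),\\
&y=0\quad\text{on }\partial\Omega\times(0,T),\qquad y(0)=y_0 .
\end{aligned}\tag{1.2}
$$
Its state space is the space $H$ of solenoidal fields of finite energy (see Section 2.1).

**Definition 1.1.** We call (1.2) *null controllable at time $T$* if every $y_0\in H$ can be steered to $y(T)=0$ by some $f\in L^2(\omega\times(0,T))^d$.

Our aim is to find all sets $\omega$ with this property. Let $d_\Omega(x,x')$ be the infimum of the lengths of paths in $\Omega$ from $x$ to $x'$, and let $D(x,L)=\{x'\in\Omega:d_\Omega(x,x')<L\}$.

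**Definition 1.2.** The set $\omega$ is *thick* if there are $L,\gamma>0$ such that
$$|\omega\cap D(x,L)|\ge\gamma\qquad\text{for all }x\in\Omega .$$
It is *strongly thick* if there are $L>0$ and $0<a\le1$ such that every $D(x,L)$ contains a point $x^*$ with $B(x^*,a)\subset\omega$.

In an exterior domain, a half-space, a layer or a straight pipe, $D(x,L)$ may be replaced by the Euclidean ball $B(x,L)$.

The difficulty of the problem comes from the pressure. Taking the curl removes it, but the vorticity satisfies no local boundary condition. The pressure also acts instantaneously at any distance. For instance, if two large chambers are joined by two distant openings, any flux through the first opening must return through the second. Hence even the necessity of thickness does not follow from the localization argument used for the heat equation.

Our main result (Theorem 3.1 in Section 3) is that (1.2) is null controllable if and only if $\omega$ is thick. It is then null controllable at every time, with cost $e^{C/T}$ for $T\le1$. Thickness is also equivalent to a spectral inequality for the Stokes operator (Theorem 2.7). The constants do not depend on the volume or the diameter of $\Omega$. For $d=2,3$ we deduce local null controllability of (1.1). For strongly thick sets we obtain local exact controllability to every flow with bounded velocity and bounded velocity gradient (Theorem 3.2). This covers Poiseuille and Couette flows at any Reynolds number, with no periodicity imposed on the perturbation.

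We know of no earlier characterization of the control sets, and of no spectral inequality, for the Stokes system in an unbounded domain with no-slip walls, even for a half-plane.

The key step is Lemma 2.4, which recovers the solution from its vorticity at a fixed distance from the walls. We cut the vorticity off in a thin wall layer and apply a Carleman estimate whose weight is strongly convex in that layer. An energy estimate shows that the vorticity cannot concentrate there, and this absorbs the error made by the cutoff. Necessity is proved by counting dimensions. The effect of the pressure across a shell can be suppressed by finitely many linear conditions. For a suitable shell, these are fewer than the degrees of freedom it encloses.

For the heat equation in unbounded domains, Micu and Zuazua [16] showed that boundary null controllability fails in a half-space, and Miller [17] gave a necessary condition on interior control sets. In $\mathbb R^d$, Egidi and Veselić [8] and Wang, Wang, Zhang and Zhang [19] proved that thickness is necessary and sufficient, using Kovrijkine's form [12] of the Logvinenko-Sereda theorem. Egidi [7] treated infinite strips. These proofs use Fourier analysis and reflection. They apply to (1.2) in $\mathbb R^d$, but not in the presence of no-slip walls.

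In bounded domains, local exact controllability of the Navier-Stokes equations is due to Imanuvilov [11] and to Fernández-Cara, Guerrero, Imanuvilov and Puel [10]. Chaves-Silva and Lebeau [4] proved the spectral inequality and the cost $e^{C/T}$ for the Stokes system in smooth bounded domains by a microlocal analysis at the boundary. Chaves-Silva, Souza and Zhang [5] extended the spectral inequality to measurable sets. Chaves-Silva, Ferreira-Silva and Souza [3] treated controls with $d-1$ components, again in bounded domains.

Several of our tools are borrowed. Coron and Guerrero [6] applied a Carleman estimate to a pressure-free derivative of the velocity and absorbed the boundary terms by energy estimates. The extension of low frequencies to one more variable goes back to Lebeau and Robbiano [13]. We treat measurable sets as Apraiz, Escauriaza, Wang and Zhang [2] do, and we use the telescoping argument of Miller [18]. The choice of a shell by volume growth is familiar from theorems of Shnol type [14]. The quadratic iteration for the nonlinear system is of the kind used in [1].

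We leave open whether thickness alone suffices for controllability to nonzero trajectories.

In Section 2 we fix the function spaces, estimate the vorticity near the walls and derive the spectral inequality. In Section 3 we state the controllability theorems and reduce them to two propositions on observability, which we then prove.

## 2. Spectral estimates for the Stokes system

### 2.1. Functional framework

The set $\Omega$ is open and connected. Uniform class $C^2$ means that there are $r_*,K_*>0$ with the following property. At every boundary point there are Cartesian coordinates $(x',x_d)$ centred there and a function $h$, with $h(0)=0$ and $\|h\|_{C^2}\le K_*$, such that within $\{|x'|<r_*,\ |x_d-h(x')|<r_*\}$ the domain is given by $x_d<h(x')$.

We write $\|\cdot\|$ and $\|\cdot\|_E$ for the norms of $L^2(\Omega)$ and $L^2(E)$. Let $H$ and $V$ be the closures in $L^2$ and in $H^1$ of the smooth, compactly supported, divergence free fields. The orthogonal complement of $H$ consists of the gradients which belong to $L^2$. Let $\mathbb P$ be the orthogonal projection onto $H$. The Stokes operator $A$ is the nonnegative self-adjoint operator in $H$ with quadratic form $\|\nabla u\|^2$ on $V$. We recall the following result ([15, Theorem III.2.1.1] and [9]).

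**Lemma 2.1.** *We have $\mathcal D(A)=V\cap H^2(\Omega)^d$ and $A=-\mathbb P\Delta$. With $C=C(d,r_*,K_*)$,*
$$\|u\|_{H^2}\le C(\|Au\|+\|u\|),\qquad u\in\mathcal D(A).\tag{2.1}$$

The vorticity $\zeta=\operatorname{curl}u$ is the matrix $\zeta_{jk}=\partial_ju_k-\partial_ku_j$, with $|\zeta|^2=\sum_{j<k}\zeta_{jk}^2$. We have $\operatorname{curl}\mathbb P=\operatorname{curl}$, and for $u\in V$,
$$\|\zeta\|=\|\nabla u\|,\qquad \Delta u_k=\sum_j\partial_j\zeta_{jk}.\tag{2.2}$$

Let $\rho=\operatorname{dist}(\cdot,\partial\Omega)$, with $\rho\equiv\infty$ if $\Omega=\mathbb R^d$, and let $\Omega_r=\{x\in\Omega:\rho(x)\ge r\}$. The domain satisfies a uniform two-sided ball condition. Hence there is $r_0\in(0,1]$ such that $\rho$ is $C^2$ on $\{0<\rho<2r_0\}$, with $|\nabla\rho|=1$ and $|\nabla^2\rho|\le1/r_0$ there. Normal coordinates on this set have Jacobian bounded above and below.

On a normal segment of length $2r_0$ we have $\sup|F|^2\le(2r_0)^{-1}\int|F|^2+2\int|F||F'|$. Integration gives
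$$\int_{\{\rho<\delta\}}|F|^2\,dx\le C\delta\,\|F\|\,\|F\|_{H^1},\qquad F\in H^1(\Omega),\quad 0<\delta\le r_0.\tag{2.3}$$

By an *$\varepsilon$-net* we mean a maximal $\varepsilon$-separated subset of $\Omega_r$. The balls of radius $\varepsilon$ about its points cover $\Omega_r$, and the balls of any fixed radius about its points have bounded overlap.

**Lemma 2.2.** *Let $\omega$ be thick and let $r>0$ be small enough.*

1. *There is $\gamma'>0$ such that every $x\in\Omega_r$ is joined, by a path in $\Omega_r$ of length at most $2L$, to a point $x^*$ with $|\omega\cap B(x^*,r/4)|\ge\gamma'$. If $\omega$ is strongly thick, we can arrange that $B(x^*,a)\subset\omega$.*
2. *There is $C_P$ such that*
$$\|u\|^2\le C_P\big(\|\nabla u\|^2+\|u\|_\omega^2\big),\qquad u\in H^1(\Omega).\tag{2.4}$$

*Proof.* 1. Applying (2.3) to a cutoff function gives $|\{\rho<r\}\cap D(x,L)|\le Cr$. So for small $r$ the set $\omega\cap D(x,L)\cap\Omega_r$ has measure at least $\gamma/2$. It is covered by a bounded number of balls of radius $r/4$ centred in it, and one of the centres serves as $x^*$. In the strongly thick case we take $r\le a$ and the point $x^*$ of Definition 1.2.

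The map $x\mapsto x+(r-\rho)_+\nabla\rho$ retracts $\Omega$ onto $\Omega_r$ and is locally $2$-Lipschitz. It takes a path of length less than $L$ from $x$ to $x^*$ to the required path.

2. If $B$ is a ball of radius $r/4$ and $E\subset B$ has measure bounded below, then $\|u\|_B\le C(\|\nabla u\|_B+\|u\|_E)$. We apply this along a chain of overlapping balls from $x^*$ to $x$, and sum the squares over an $r/4$-net. This bounds $\|u\|_{\Omega_r}^2$ by the right side of (2.4). By (2.3), the integral over $\{\rho<r\}$ is at most $\frac12\|u\|_{H^1}^2$ for small $r$. ∎

For the rest of this section $\omega$ is thick. We fix $r$ as in Lemma 2.2, with $r\le r_0/(12d+14)$. Unless stated otherwise, constants depend only on $d,r_*,K_*$, the thickness parameters and the number $M$ below.

### 2.2. Linearized system and its vorticity

Let $0<T\le1$, and let $b$ be a measurable, divergence free field on $\Omega\times(0,T)$ with $|b|+|\nabla b|\le M$. The linearization of the Navier-Stokes equations at $b$ is
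$$y'+Ay+\mathbb P\big[(b\cdot\nabla)y+(y\cdot\nabla)b\big]=\mathbb P(1_\omega f).\tag{2.5}$$
For the Stokes system, $b=0$ and we take $M=0$. After reversing time, and writing $b(t)$ again for $b(T-t)$, the adjoint problem is
$$z'+Az=\mathbb P\big[(\nabla z+\nabla z^{\top})b\big].\tag{2.6}$$

For $z(0)\in V$ it has a unique solution in $C([0,T];V)\cap L^2(0,T;\mathcal D(A))$, and
$$\frac d{dt}\|z\|^2+\|\nabla z\|^2\le4M^2\|z\|^2,\qquad \frac d{dt}\|\nabla z\|^2+\|Az\|^2\le4M^2\|\nabla z\|^2.\tag{2.7}$$
Together with (2.1) this gives
$$\sup_t\|z(t)\|_V^2+\int_0^T\|z\|_{H^2}^2\,dt\le C\|z(0)\|_V^2.\tag{2.8}$$

We set
$$\zeta=\operatorname{curl}z,\qquad Z=(\zeta,Mz),\qquad \mathcal E=|Z|^2+|\nabla Z|^2 .$$
The curl of (2.6) gives $|\partial_t\zeta-\Delta\zeta-(b\cdot\nabla)\zeta|\le CM|\nabla z|$. By this and (2.2), every component of $Z$ satisfies
$$|(\Delta-\epsilon\partial_t)Z_j|\le C|\nabla Z|,\tag{2.9}$$
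where $\epsilon=1$ for the components of $\zeta$ and $\epsilon=0$ for those of $Mz$. For the Stokes system, $\mathcal E$ involves only the vorticity.

**Lemma 2.3.** *Let $m\ge1$ and $k=(6d+7)m$. Let $G\subset\Omega$ be open, and let $\psi\in C^2(G)$ satisfy $0<\psi<1/k$, $|\nabla\psi|=1$ and $|\nabla^2\psi|\le m$. For $\sigma\ge1$ and $g\in W^{2,\infty}(0,T)$ with $|g'|\le\sigma^2$ and $|g''|\le2\sigma^3$, put*
$$\varphi(s)=2s+\frac{ks^2}2+\frac{e^{-\sigma s}-1}{\sigma},\qquad \Phi(x,t)=\tau\varphi(\psi(x))-g(t).$$
*There are $\Lambda_0\ge1$ and $C$, depending only on $d,m,M$, such that for $\tau\ge\Lambda_0\sigma$,*
$$
\begin{aligned}
&\iint e^{2\Phi}\eta^2\big(\tau|\nabla Z|^2+\tau^3\varphi''(\psi)|Z|^2\big)\\
&\qquad\le C\iint e^{2\Phi}\Big(\big(\eta_t^2+|\Delta\eta|^2+\tau|\nabla\eta|^2\big)|Z|^2+|\nabla\eta|^2|\nabla Z|^2\Big).
\end{aligned}\tag{2.10}
$$
*Here $\eta$ is any bounded $C^2$ function with bounded derivatives whose support is at positive distance from the complement of $G\times(0,T)$.*

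*Proof.* On $[0,1/k]$ we have
$$1\le\varphi'\le3,\qquad \varphi''=k+\sigma e^{-\sigma s},\qquad|\varphi'''|\le\sigma\varphi'',\qquad|\varphi''''|\le\sigma^2\varphi''.\tag{2.11}$$
Let $v\in C_c^\infty(G\times(0,T))$ and $w=e^\Phi v$. Put
$$Q=\tau^2\varphi'^2-\epsilon g',\qquad \beta=\tau\big(\varphi''+(3d+7)m\big),$$
where $\varphi$ and its derivatives are evaluated at $\psi$. Then
$$e^\Phi(\Delta-\epsilon\partial_t)v=L_1w+L_2w+(\beta-\Delta\Phi)w,$$
with $L_1=\Delta+Q$ and $L_2=-2\nabla\Phi\cdot\nabla-\beta-\epsilon\partial_t$. Since $\Delta\Phi=\tau\varphi''+\tau\varphi'\Delta\psi$, we have $7m\tau\le\beta-\Delta\Phi\le k\tau$.

Integration by parts gives
$$
\begin{aligned}
2\iint L_1w\,L_2w={}&\iint\Big(4\nabla^2\Phi(\nabla w,\nabla w)+2(\beta-\Delta\Phi)|\nabla w|^2\Big)\\
&+\iint\Big(2\nabla Q\cdot\nabla\Phi-2(\beta-\Delta\Phi)Q-\Delta\beta-\epsilon g''\Big)w^2 .
\end{aligned}
$$
As $\nabla^2\Phi\ge-3m\tau$, the first integrand is at least $2\tau|\nabla w|^2$. Next, $2\nabla Q\cdot\nabla\Phi=4\tau^3\varphi'^2\varphi''$, $\Delta\beta=\tau(\varphi''''+\varphi'''\Delta\psi)$ and $\varphi''\ge k$. So the coefficient of $w^2$ is at least
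$$\big(2\tau^3-3\tau\sigma^2-dm\tau\sigma-2\sigma^3\big)\varphi''\ge\tau^3\varphi''$$
if $\Lambda_0$ is large. Therefore
$$\iint\big(2\tau|\nabla w|^2+\tau^3\varphi''w^2\big)\le\iint|L_1w+L_2w|^2\le2\iint e^{2\Phi}|(\Delta-\epsilon\partial_t)v|^2+2k^2\tau^2\iint w^2 .$$
The last term is absorbed for large $\Lambda_0$. Since $e^{2\Phi}|\nabla v|^2\le2|\nabla w|^2+18\tau^2w^2$, we obtain
$$\iint e^{2\Phi}\big(\tau|\nabla v|^2+\tau^3\varphi''v^2\big)\le C\iint e^{2\Phi}|(\Delta-\epsilon\partial_t)v|^2 .$$

For $v=\eta Z_j$, the functions $v$, $\nabla v$ and $(\Delta-\epsilon\partial_t)v$ are square integrable. The inequality therefore extends to this $v$ by truncation and mollification. We sum over $j$ and use $\eta^2|\nabla Z|^2\le2|\nabla(\eta Z)|^2+2|\nabla\eta|^2|Z|^2$. The term $C\eta^2|\nabla Z|^2$ which comes from (2.9) is absorbed for large $\Lambda_0$, and (2.10) follows. ∎

To account for very low frequencies we introduce
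$$J(t)=\big(\|z(t)\|^2-2C_P\|\nabla z(t)\|^2\big)_+ .$$
By (2.4), $J(t)\le C_P\|z(t)\|_\omega^2$.

**Lemma 2.4.** *There is $C$ such that, for $0<T\le1$ and $\sigma\ge C/T$, every solution of (2.6) with $z(0)\in V$ satisfies*
$$\|z(T)\|_V^2\le e^{C\sigma}\mathcal O(z)+e^{-\sigma}\|z(0)\|_V^2,\qquad \mathcal O(z)=\int_{T/8}^{7T/8}\Big(\int_{\Omega_r}\mathcal E\,dx+J(t)\Big)dt.\tag{2.12}$$

*Proof.* Let $g(t)=\sigma^2(t-T/2)^2/T$. It satisfies the hypotheses of Lemma 2.3, because $\sigma\ge1/T$. Choose a smooth $\theta(t)\in[0,1]$, supported in $[T/8,7T/8]$ and equal to one on $[T/4,3T/4]$, with $|\theta'|\le C/T$. On the support of $\theta'$ we have $2g\ge\sigma^2T/8$. Put
$$X=\int_0^T\theta^2e^{-2g}\|\nabla z\|^2dt,\qquad \mathcal R=\mathcal O(z)+\sigma^2e^{-\sigma^2T/8}\|z(0)\|_V^2 .$$

1. *The vorticity does not concentrate at the wall.* We multiply the second inequality in (2.7) by $\theta^2e^{-2g}$ and integrate by parts. Using (2.1), (2.8) and $\|z\|^2\le2C_P\|\nabla z\|^2+J$, we get
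$$\int_0^T\theta^2e^{-2g}\|z\|_{H^2}^2\,dt\le C(\sigma^2X+\mathcal R).\tag{2.13}$$
By (2.3), $\int_{\{\rho<\delta\}}|\zeta|^2\le C\delta(\sigma\|\nabla z\|^2+\sigma^{-1}\|z\|_{H^2}^2)$. Hence there is a fixed $c>0$ such that, for $\delta=c/\sigma$,
$$\int_0^T\theta^2e^{-2g}\int_{\{\rho<\delta\}}|\zeta|^2\le\tfrac12(X+\mathcal R).$$
We may assume $\delta<r$. Since $\|\zeta\|=\|\nabla z\|$, it follows that
$$X\le2X_1+3\mathcal R,\qquad X_1=\int_0^T\theta^2e^{-2g}\int_{\{\delta\le\rho<r\}}|\zeta|^2.\tag{2.14}$$

2. *Estimate of $X_1$.* We apply Lemma 2.3 with $G=\{0<\rho<2r\}$, $\psi=\rho$, $m=1/r_0$ and $\tau=\Lambda\sigma$, where $\Lambda\ge\max(\Lambda_0,2/c)$. We take $\eta=\theta(t)\chi(\rho)$, where $\chi=1$ on $[2/\tau,r]$ and $\chi$ is supported in $[1/\tau,3r/2]$. We can arrange that $|\chi^{(j)}|\le C\tau^j$ on $[1/\tau,2/\tau]$ and $|\chi^{(j)}|\le C$ on $[r,3r/2]$, for $j\le2$.

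   For $\delta\le\rho<r$ we have $\chi=1$ and, by (2.11),
$$\varphi''e^{2\tau\varphi}\ge\sigma e^{(2\tau-\sigma)\rho}\ge\sigma e^{c\Lambda}.$$
So the left side of (2.10) is at least $\tau^3\sigma e^{c\Lambda}X_1$.

   On the right side, the terms with spatial derivatives of $\eta$ in $\{\rho\le2/\tau\}$ carry a weight $e^{2\tau\varphi}\le e^{12}$. By (2.13) they are at most
$$C\int_0^T\theta^2e^{-2g}\big(\tau^4\|Z\|^2+\tau^2\|\nabla Z\|^2\big)dt\le C\tau^4(X+\mathcal R).$$
All other terms are supported in $\Omega_r\times[T/8,7T/8]$ or contain $\theta'$. Since $2\varphi\le12r\le1$, they are at most $C\tau e^\tau\mathcal R$. Thus
$$X_1\le C\Lambda e^{-c\Lambda}\,(X+e^\tau\mathcal R),$$
with $C$ independent of $\Lambda$. We fix $\Lambda$ so that $C\Lambda e^{-c\Lambda}\le1/4$. Then (2.14) gives $X\le Ce^{\Lambda\sigma}\mathcal R$.

3. *Conclusion.* For $|t-T/2|\le1/(4\sigma)$ we have $\theta=1$ and $2g\le\sigma$. By (2.7), $\|z(T)\|_V^2\le C(\|\nabla z(t)\|^2+J(t))$. Averaging over these $t$ gives
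$$\|z(T)\|_V^2\le C\sigma e^\sigma(X+\mathcal R)\le e^{C\sigma}\mathcal R .$$
This implies (2.12) when $\sigma T$ is large enough. ∎

**Remark 1.** Without the term $\sigma e^{-\sigma s}$ in $\varphi''$, the factor $\Lambda e^{-c\Lambda}$ in step 2 would be $\sigma\Lambda e^{-c\Lambda}$. That would force $\Lambda\sim\log\sigma$, and a logarithmic loss in Theorems 2.7 and 3.1.

### 2.3. Low frequencies

For $\mu\ge1$, let $H_\mu$ be the range of the spectral projection $1_{[0,\mu^2]}(A)$. We use the following known result on analytic functions [2, Theorem 4].

**Lemma 2.5.** *Let $F$ be real analytic in a ball $B_{2R}\subset\mathbb R^n$. Suppose that, for every $j\ge0$, its derivatives of order $j$ are bounded there by $\Gamma j!\,\varrho^{-j}$. Let $E\subset B_R$ be measurable with $|E|\ge\gamma'>0$. Then*
$$\sup_{B_R}|F|\le C\|F\|_E^{\alpha}\,\Gamma^{1-\alpha},$$
*where $C$ and $\alpha\in(0,1)$ depend only on $n,R,\varrho,\gamma'$.*

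**Lemma 2.6.** *For $u\in H_\mu$, let $u_s=\cosh(s\sqrt A)u$ and $W(s)=\operatorname{curl}u_s$. For every $S\ge1$ there are $C$ and $\alpha\in(0,1)$, independent of $\mu$ and $u$, such that*
$$\int_{-S}^S\int_{\Omega_r}\big(|W|^2+|\nabla W|^2\big)\,dx\,ds\le e^{C\mu}\|u\|_\omega^{2\alpha}\|u\|^{2-2\alpha}.$$

*Proof.* By (2.1),
$$\|u_s\|_{H^2}\le C\mu^2e^{\mu|s|}\|u\|.\tag{2.15}$$
We have $\partial_s^2W=\operatorname{curl}Au_s=-\Delta W$. By (2.2), the function $\Delta u_s$ is then harmonic in $(s,x)\in\mathbb R\times\Omega$ as well, and it is even in $s$. Define
$$\widetilde u(s)=u-\int_0^s(s-s')\,\Delta u_{s'}\,ds'.$$
Taylor's formula gives $\Delta\widetilde u=\Delta u_s=-\partial_s^2\widetilde u$ and $\operatorname{curl}\widetilde u=W$. Thus $\widetilde u$ is an even harmonic extension of $u$ to $\mathbb R\times\Omega$.

Fix $x\in\Omega_r$, and let $B_x=\Omega\cap B(x,2L+1)$. Let $\Gamma_x$ be the $L^2$ norm of $\widetilde u$ on $(-S-1,S+1)\times B_x$. Call a quantity *small* if it is at most $C\|u\|_{\omega\cap B_x}^\alpha\Gamma_x^{1-\alpha}$, with $C$ and $\alpha\in(0,1)$ independent of $x,\mu,u$.

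Let $x'$ lie on the path of Lemma 2.2 and let $|s|\le S$. By interior estimates for harmonic functions, the derivatives of $\widetilde u$ of order $j$ are bounded by $C^{j+1}j!\,\Gamma_x$ in the ball of radius $r/2$ about $(s,x')$. We now propagate smallness in three steps.

1. We apply Lemma 2.5 to $u$, first with $E=\omega\cap B(x^*,r/4)$, and then along a chain of a fixed number of overlapping balls from $x^*$ to $x$. This shows that $u$ is small on $B(x,r/4)$.

2. The function $u$ extends holomorphically to a polydisc of fixed radius about $x$, where it is bounded by $C\Gamma_x$. By the two-constants theorem, applied in each variable in turn, $u$ is small on a smaller polydisc. Let $\varepsilon$ be its supremum there. Cauchy's inequalities give $|\Delta^ju|\le C^j(2j)!\,\varepsilon$ in a fixed neighbourhood of $x$. Since
$$\widetilde u(s)=\sum_{j\ge0}\frac{s^{2j}}{(2j)!}(-\Delta)^ju$$
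near $s=0$, the function $\widetilde u$ is small on a ball of fixed radius about $(0,x)$ in $\mathbb R^{1+d}$.

3. We apply Lemma 2.5 in $\mathbb R^{1+d}$ along the segment $[-S,S]\times\{x\}$. Then $\widetilde u$ is small within distance $r/4$ of this segment. By interior estimates, $W$ and $\nabla W$ are small on $[-S,S]\times B(x,r/8)$.

We sum the squares over an $r/8$-net, using Hölder's inequality and bounded overlap. By (2.15), $\sum_x\Gamma_x^2\le e^{C\mu}\|u\|^2$, and the lemma follows. ∎

**Theorem 2.7.** *If $\omega$ is thick, there is $C=C(d,r_*,K_*,L,\gamma)$ such that*
$$\|u\|\le e^{C\mu}\|u\|_\omega\qquad\text{for all }\mu\ge1,\ u\in H_\mu.\tag{2.16}$$

*Proof.* If $\|u\|^2\le2C_P\|u\|_\omega^2$, there is nothing to prove. Otherwise (2.4) gives $\|u\|^2\le2C_P\|\nabla u\|^2$.

Let $T=1/\mu$ and $z(t)=e^{(T-t)A}u$. This solves (2.6) with $M=0$. The quotient $\|\nabla e^{tA}u\|^2/\|e^{tA}u\|^2$ is nondecreasing in $t$, since $\log\|e^{tA}u\|^2$ is convex. Hence $J\equiv0$. Moreover $\|z(0)\|_V^2\le e^{2\mu}\|u\|_V^2$. Lemma 2.4, with $\sigma$ a large fixed multiple of $\mu$, therefore gives
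$$\|u\|\le e^{C_1\mu}\sup_{T/8\le t\le T}\mathcal N(e^{tA}u),\qquad \mathcal N(v)^2=\|\operatorname{curl}v\|_{\Omega_r}^2+\|\nabla\operatorname{curl}v\|^2_{\Omega_r}.\tag{2.17}$$

By the spectral theorem,
$$e^{tA}u=\frac1{\sqrt{4\pi t}}\int_{\mathbb R}e^{-s^2/4t}\,u_s\,ds .$$
For $T/8\le t\le T$ the kernel is at most $C\mu^{1/2}e^{-\mu s^2/4}$. If $S\ge8$, then by (2.15) the part $|s|>S$ contributes at most $C\mu^{3/2}e^{-\mu S}\|u\|$ to $\mathcal N(e^{tA}u)$.

Since $C_1$ does not depend on $S$, we can fix $S$ so that this part contributes at most $\|u\|/2$ to the right side of (2.17), for all $\mu\ge1$. Lemma 2.6 bounds the part $|s|\le S$. We obtain $\|u\|\le e^{C\mu}\|u\|_\omega^\alpha\|u\|^{1-\alpha}$, which is (2.16). ∎

## 3. Null controllability

We can now state the main results.

**Theorem 3.1.** *Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a domain of uniform class $C^2$, and let $\omega\subset\Omega$ be measurable. The following are equivalent.*

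1. *The set $\omega$ is thick.*
2. *The spectral inequality (2.16) holds for some $C$.*
3. *System (1.2) is null controllable at every time $T>0$, and there is $C$ such that for $T\le1$ the control can be chosen with $\|f\|_{L^2}\le e^{C/T}\|y_0\|$.*
4. *System (1.2) is null controllable at some time $T>0$.*

**Theorem 3.2.** *Let $\Omega$ be as above, with $d\in\{2,3\}$, and let $0<T\le1$. Let $\overline U$ solve the uncontrolled Navier-Stokes equations in $\Omega\times(0,T)$, with arbitrary boundary values and with $|\overline U|+|\nabla\overline U|\le M$. Assume that $\omega$ is strongly thick, or that $\omega$ is thick and $\overline U=0$.*

*Then there is $C$, independent of $T$, with the following property. For every $y_0\in V$ with $\|y_0\|_V\le e^{-C/T}$, there is $f\in L^2(\omega\times(0,T))^d$ for which the Navier-Stokes equations with force $1_\omega f$ have a solution $U=\overline U+y$ with*
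$$y\in C([0,T];V)\cap L^2(0,T;\mathcal D(A)),\qquad y(0)=y_0,\qquad y(T)=0 .$$

Both theorems follow from the next two propositions.

**Proposition 1.** *Assume that $b=0$ and (2.16) holds, or that $\omega$ is strongly thick. Then for $0<T\le1$ every solution of (2.6) with $z(0)\in H$ satisfies*
$$\|z(T)\|^2\le e^{C/T}\int_0^T\|z(t)\|_\omega^2\,dt.\tag{3.1}$$

**Proposition 2.** *Suppose that, for some $T>0$ and some $C$,*
$$\|e^{-TA}y\|^2\le C\int_0^T\|e^{-tA}y\|_\omega^2\,dt\qquad\text{for all }y\in H.\tag{3.2}$$
*Then $\omega$ is thick.*

*Proof of Theorem 3.1.* Solutions of (2.5) and (2.6) satisfy
$$\langle y(T),z(0)\rangle-\langle y(0),z(T)\rangle=\int_0^T\langle1_\omega f(t),z(T-t)\rangle\,dt .$$
By the usual duality argument, null controllability with $\|f\|_{L^2}\le K\|y_0\|$ is equivalent to $\|z(T)\|^2\le K^2\int_0^T\|z\|_\omega^2\,dt$. By the closed graph theorem, null controllability implies such a bound for some $K$.

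So Theorem 2.7 gives $1\Rightarrow2$, Proposition 1 gives $2\Rightarrow3$, and Proposition 2 gives $4\Rightarrow1$. The implication $3\Rightarrow4$ is trivial. ∎

*Proof of Theorem 3.2.* The equation for $y$ is (2.5) with $b=\overline U$ and the additional source $-\mathbb P(y\cdot\nabla)y$. On a subinterval $I$ of length $s$, let $\mathcal X=C(I;V)\cap L^2(I;\mathcal D(A))$.

Suppose that the state at the beginning of $I$ has norm $\varepsilon$ in $V$. By Proposition 1 and the energy estimates, there is a control $f$ which steers the linear solution $Y$ to zero on $I$, with $\|f\|_{L^2}+\|Y\|_{\mathcal X}\le e^{C/s}\varepsilon$. Since $H^2(\Omega)\subset L^\infty(\Omega)$ for $d\le3$,
$$\|(v\cdot\nabla)w\|_{L^2(\Omega\times I)}\le C\|v\|_{\mathcal X}\|w\|_{\mathcal X}.$$
If $\|Y\|_{\mathcal X}$ is small, the contraction principle gives a solution $y$ of the nonlinear equation with the same control, and $\|y-Y\|_{\mathcal X}\le C\|Y\|_{\mathcal X}^2$.

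Hence there is $C_1$ such that, whenever $\varepsilon\le e^{-2C_1/s}$, we have $\|f\|_{L^2}+\|y\|_{\mathcal X}\le e^{-C_1/s}$, and the state at the end of $I$ has norm at most $e^{C_1/s}\varepsilon^2\le e^{-3C_1/s}$.

We use consecutive intervals of lengths $s_j=\frac T3(\frac23)^j$, $j\ge0$. Since $3/s_j=2/s_{j+1}$, the construction can be repeated indefinitely if $\|y_0\|_V\le e^{-6C_1/T}$. The norms of the controls and of the states on these intervals are summable, and $y(t)\to0$ in $V$ as $t\to T$. ∎

For nonzero $b$ the solution of (2.6) need not be analytic. The next lemma takes the place of Lemma 2.6 in that case.

**Lemma 3.3.** *Let $\omega$ be strongly thick. For $0<T\le1$, $\sigma\ge C/T$ and $z(0)\in V$,*
$$\mathcal O(z)\le e^{C\sigma}\int_0^T\|z\|_\omega^2\,dt+e^{-\sigma}\|z(0)\|_V^2 .$$

*Proof.* Let $R=r/3$, $m=2/R$ and $\ell=1/((6d+7)m)$. Let $x_0\in\Omega_r$, and write $B_s=B(x_0,s)$. Fix $\kappa>0$, and let $I'\subset I\subset(0,T)$ be intervals with $\operatorname{dist}(I',\partial I)\ge\kappa T$. We first show that for $\sigma\ge C/T$,
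$$\int_{I'}\int_{B_{R-\ell/2}}\mathcal E\le e^{C\sigma}\int_I\int_{B_{R-3\ell/4}}\mathcal E+e^{-\sigma}\int_I\int_{B_R}\mathcal E,\tag{3.3}$$
where $C$ also depends on $\kappa$.

We apply Lemma 2.3 with $\psi=R-|x-x_0|$, $G=\{0<\psi<\ell\}$, $\tau=\Lambda_0\sigma$ and $g=\sigma^2\operatorname{dist}(t,I')^2/(2T)$. We take $\eta=\theta(t)\chi(\psi)$. Here $\chi\in C_c^\infty(0,\ell)$ equals one on $[\ell/12,3\ell/4]$, and $\theta\in C_c^\infty(I)$ equals one within distance $\kappa T/2$ of $I'$, with $|\theta'|\le C/T$. Since $s\le\varphi(s)\le3s$, the weight $e^{2\Phi}$ is

- at least $e^{\tau\ell}$ where $\psi\ge\ell/2$ and $t\in I'$;
- at most $e^{\tau\ell/2}$ where $\psi\le\ell/12$;
- at most $e^{6\tau\ell-\kappa^2\sigma^2T/4}$ where $\theta'\ne0$;
- at most $e^{6\tau\ell}$ everywhere.

For large $\sigma T$, (2.10) therefore gives (3.3) with $e^{-c\sigma}$ in place of $e^{-\sigma}$, for some $c\in(0,1)$. Replacing $\sigma$ by $\sigma/c$ proves (3.3).

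Inequalities of this form can be composed. If $a_{j+1}\le e^{C\sigma}a_j+e^{-\sigma}\Gamma$ for $j=0,1$ and all large $\sigma$, we use the first one with $(C+1)\sigma$ in place of $\sigma$. This gives $a_2\le e^{C'\sigma}a_0+2e^{-\sigma}\Gamma$, and the factor $2$ is removed by doubling $\sigma$.

Let $x\in\Omega_r$. We compose (3.3) along a fixed number $n$ of centres, spaced at most $\ell/4$ apart, on the path from $x^*$ to $x$. With $\kappa=1/(16n)$ we obtain
$$\int_{T/8}^{7T/8}\int_{B(x,R/2)}\mathcal E\le e^{C\sigma}\int_{T/16}^{15T/16}\int_{B(x^*,R)}\mathcal E+e^{-\sigma}\int_0^T\int_{\Omega\cap B(x,2L+1)}\mathcal E .$$
Caccioppoli's inequality for the vorticity equation, followed by interpolation, bounds the first integral on the right by
$$\frac CT\int_0^T\|z\|_{H^1(B(x^*,2R))}^2dt\le\frac CT\int_0^T\|z\|_{B(x^*,3R)}\,\|z\|_{H^2(B(x^*,3R))}\,dt .$$
Here $B(x^*,3R)\subset\omega$. We sum over an $R/2$-net and use (2.8) and the bound for $J$. With $N=\int_0^T\|z\|_\omega^2\,dt$, this gives
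$$\mathcal O(z)\le e^{C\sigma}N^{1/2}\|z(0)\|_V+Ce^{-\sigma}\|z(0)\|_V^2+C_PN .$$
Young's inequality and a doubling of $\sigma$ complete the proof. ∎

**Proof of Proposition 1.** By density we may take $z(0)\in V$. Let $|\cdot|_*$ be the norm of $H$ under the first hypothesis, and the norm of $V$ under the second. We claim that there is $C_0$ such that, for $0\le t'<t''\le T$ and $\sigma\ge C_0/(t''-t')$,
$$|z(t'')|_*^2\le e^{C_0\sigma}\int_{t'}^{t''}\|z\|_\omega^2\,dt+e^{-\sigma}|z(t')|_*^2.\tag{3.4}$$

For strongly thick $\omega$, this follows by composing Lemmas 2.4 and 3.3 on $(t',t'')$. If $b=0$, we apply (2.16) to the projection of $z(t)$ onto $H_\sigma$. For $t$ in the second half of $(t',t'')$ this gives
$$\|z(t'')\|\le\|z(t)\|\le e^{C\sigma}\|z(t)\|_\omega+(1+e^{C\sigma})e^{-\sigma^2(t''-t')/2}\|z(t')\| .$$
Squaring and averaging in $t$ yields (3.4).

Now put $q=C_0/(C_0+1)$, $t_j=Tq^j$ and $\sigma_j=C_0/(t_j-t_{j+1})$. Then $(C_0+1)\sigma_j=C_0\sigma_{j+1}$, so (3.4) becomes
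$$e^{-C_0\sigma_j}|z(t_j)|_*^2-e^{-C_0\sigma_{j+1}}|z(t_{j+1})|_*^2\le\int_{t_{j+1}}^{t_j}\|z\|_\omega^2\,dt .$$
Summing over $j\ge0$ gives (3.1). ∎

**Proof of Proposition 2.** Suppose that $\omega$ is not thick. We construct approximate eigenfunctions of $A$ which are almost invisible from $\omega$. Let $K$ be a large integer. In this proof the constants $C,c$ do not depend on $K$.

1. *Cells.* We cover $\Omega$ by open sets $Q_j\subset\Omega$ such that every unit ball meets a bounded number of them. Each $Q_j$ is either a ball of fixed small radius or a boundary patch $\{|x'|<r',\ h(x')-r'<x_d<h(x')\}$ with $r'$ fixed and small. These cells have $d_\Omega$-diameter less than one, contain balls of a fixed radius $r''$, and satisfy the Poincaré-Wirtinger inequality with a uniform constant. We choose a measurable partition of $\Omega$ into sets $E_j\subset Q_j$.

   For $x_0\in\Omega$ and $R\ge1$, let $n(R)$ be the number of cells which meet $D(x_0,R)$. Then $1\le n(R)\le CR^d$, and $D(x_0,R+1)$ contains at least $c\,n(R)$ disjoint balls of radius $r''$.

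   A sequence of polynomial growth cannot grow geometrically for long. Hence there is $R_K$, independent of $x_0$, such that for some $R\in[1,R_K]$,
$$n(R+K+2)-n(R)<\frac{c\,n(R)}{2K}.\tag{3.5}$$
Since $\omega$ is not thick, we can choose $x_0$ so that $|\omega\cap D(x_0,R_K+K+2)|$ is as small as we wish. By the Hölder and Sobolev inequalities, we can therefore arrange that
$$\|u\|_{\omega\cap D(x_0,R+K+2)}\le K^{-1}\|u\|_V,\qquad u\in V.\tag{3.6}$$

   Define
$$\chi(x)=\min\big\{1,\ K^{-1}(R+1+K-d_\Omega(x,x_0))_+\big\}.$$
Then $|\nabla\chi|\le1/K$, and $\nabla\chi$ vanishes outside the shell $\{R+1\le d_\Omega(\cdot,x_0)\le R+1+K\}$. Let $\mathcal J$ index the cells which meet this shell. Their number is at most the left side of (3.5).

2. *Removing the effect of the pressure.* Fix a smooth divergence free field $\phi_0\ne0$ with compact support in $B(0,r'')$, and let $\lambda_0=2\|\nabla\phi_0\|^2/\|\phi_0\|^2$. Let $\mathcal F$ be the span of the translates of $\phi_0$ to the disjoint balls above. We split $[0,\lambda_0)$ into $K$ equal intervals, with spectral projections $\Pi_1,\dots,\Pi_K$. For $u\in\mathcal D(A)$, define $p_u$ by $Au=-\Delta u+\nabla p_u$, with zero mean on one fixed cell.

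   We impose on $\phi\in\mathcal F$ that each of the fields $u=\Pi_i\phi$ satisfy
$$\int_{E_j}\nabla\chi\cdot u\,dx=0,\qquad\int_{Q_j}p_u\,dx=0\qquad(j\in\mathcal J).\tag{3.7}$$
By (3.5), these are $2K|\mathcal J|<\dim\mathcal F$ linear conditions. So they hold for some $\phi$ with $\|\phi\|=1$.

   Since $\|\nabla\phi\|^2=\lambda_0/2$, we have $\sum_i\|\Pi_i\phi\|^2\ge1/2$. Choose $i$ with $\|\Pi_i\phi\|^2\ge1/(2K)$. Let $u=\Pi_i\phi/\|\Pi_i\phi\|$, and let $\lambda$ belong to the $i$th interval. As $\chi=1$ on the support of $\phi$, we have
$$\|\chi u\|\ge\langle u,\phi\rangle\ge(2K)^{-1/2},\qquad\|(A-\lambda)u\|\le\lambda_0/K,\qquad\|u\|_{H^2}+\|\nabla p_u\|\le C.\tag{3.8}$$

3. *Cutting off.* Let $y=\mathbb P(\chi u)$. If $\nabla q\in L^2(\Omega)^d$, then $q\in H^1(Q_j)$ for every $j$; let $q_j$ be its mean on $Q_j$. The field $\chi u$ belongs to $H_0^1$ and has bounded support. So the first condition in (3.7) gives
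$$|\langle\chi u,\nabla q\rangle|=\Big|\sum_{j\in\mathcal J}\int_{E_j}(q-q_j)\,\nabla\chi\cdot u\,dx\Big|\le\frac CK\|\nabla q\|.\tag{3.9}$$
Hence $\|y-\chi u\|\le C/K$. By (3.6) and (3.8),
$$\|y\|\ge(2K)^{-1/2}-C/K,\qquad\|y\|_\omega\le C/K.\tag{3.10}$$

   Next let $v\in\mathcal D(A)$. Writing $Av=-\Delta v+\nabla p_v$ and integrating by parts, we find
$$
\begin{aligned}
\langle y,(A-\lambda)v\rangle={}&\langle(A-\lambda)u,\chi v\rangle+\langle\chi u,\nabla p_v\rangle+\int_\Omega p_u\,\nabla\chi\cdot v\,dx\\
&+\int_\Omega\big(\nabla(\chi u):\nabla v-\nabla u:\nabla(\chi v)\big)\,dx .
\end{aligned}
$$
Each of the four terms is at most $CK^{-1}\|(1+A)v\|$ in absolute value. For the first we use (3.8), and for the second (3.9) and (2.1). For the third, the second condition in (3.7) gives $\sum_{j\in\mathcal J}\|p_u\|_{Q_j}^2\le C\|\nabla p_u\|^2$. In the fourth, only terms containing $\nabla\chi$ remain. Therefore
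$$\|(A-\lambda)(1+A)^{-1}y\|\le C/K .$$

4. *Contradiction.* For $s\ge0$, $0\le\lambda\le\lambda_0$ and $0\le t\le T$, we have $|e^{-ts}-e^{-t\lambda}|\le C|s-\lambda|/(1+s)$. By the spectral theorem, $\|e^{-tA}y-e^{-t\lambda}y\|\le C/K$ on $[0,T]$. Inserting this and (3.10) in (3.2), we obtain $(2K)^{-1/2}\le C/K$. This is false for large $K$. ∎
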